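\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Real}{{\mathbb R}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\trdeg}{\operatorname{trdeg}}
\newcommand{\init}{\operatorname{in}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title[Tightness of topological lower bounds]
{On the tightness of topological lower bounds for algebraic computation trees}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{2020 Mathematics Subject Classification 68Q17, 14P25, 52C35}

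\begin{abstract}
We prove an exponential lower bound on the height of algebraic decision trees.
For an explicit subset of $\Real^n$, which can be recognized with tests of degree $D=\Theta(n^{1/3})$,
every tree with such tests has height $2^{\Omega(n^{1/3})}$.
Bounds in terms of Betti numbers are only polynomial for this set.

For unrestricted algebraic computation trees we show that a union $\Sigma$ of $s$ hyperplanes in $\Real^n$ may require height
$$\frac{c_1n^2\log s}{\log n}-c_2n^2,$$
while Betti numbers never give more than $O(n\log s)$.
This is optimal up to a factor $O(\log^2n)$.

We also prove a converse to Ben-Or's theorem.
If the hyperplanes have integer coefficients of at most $n$ bits, then height
$$O(\log {\rm b}_0(\Real^n\setminus\Sigma)+n^2)$$
suffices, with all arithmetic operations counted.
In particular, the complexity of the real Knapsack problem for algebraic computation trees is $\Theta(n^2)$.
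\end{abstract}
\maketitle

\section{Introduction}

Most lower bounds for deciding membership in a semialgebraic set come from the topology of the set.
This paper asks how close such bounds are to the true complexity.
We use two standard models (see \cite{BCS}).

\begin{definition}
An {\em algebraic computation tree} is a finite rooted tree with three kinds of vertices.
A computation vertex applies one of $+,-,\times,/$ to two operands, each being an input variable, a real
constant, or a value computed earlier on the path. No input may cause a division by zero.
A branch vertex has three children, one for each sign of its operand.
A leaf is labelled ``Yes'' or ``No''.

An {\em algebraic decision tree of degree $D$} has only leaves and branch vertices. Each branch vertex tests the
sign of an arbitrary real polynomial of degree at most $D$ in the input variables.

A tree {\em tests membership} in the set of inputs that reach Yes leaves.
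It {\em locates} inputs with respect to a family of functions if each function has a constant sign on the
inputs reaching any one leaf.
\end{definition}

Dobkin and Lipton \cite{DL} obtained the bound $\Omega(n^2)$ for {\em Knapsack} by counting connected components.
Their argument was extended from linear tests to tests of bounded degree by Steele and Yao \cite{SY}, and to
computation trees by Ben-Or \cite{Ben-Or}.
Yao \cite{Yao} replaced the number of components by the total Borel--Moore Betti number.
Gabrielov and Vorobjov \cite{GV}, whose paper is our starting point, treated singular Betti numbers of arbitrary
semialgebraic sets and of their projections.

These results share a ceiling.
For a set defined by $s\ge2$ polynomials of degree at most $d$ in $n$ variables, they give at most $O(n\log(sd))$.
So do the bounds in terms of faces of polyhedra \cite{GKV}.
The larger bounds for decision trees known to us either allow only tests of a special form \cite{ErS, Er},
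or concern the number of vertices rather than the height \cite{GKY}.

Upper bounds have been studied mostly for arrangements of $s$ hyperplanes.
Meyer auf der Heide \cite{MadH} found trees of polynomial height for Knapsack, and Meiser \cite{Me} treated all
arrangements.
Kane, Lovett and Moran \cite{KLM} solve Knapsack with $O(n^2\log n)$ linear tests, and Hopkins, Kane, Lovett and Mahajan
\cite{HKLM} handle any arrangement with an expected number $n^{1+o(1)}\log s$ of linear tests.
A linear test may cost $n$ operations, so for Knapsack these results give computation trees of roughly cubic height.
Counting all operations, Ezra, Har-Peled, Kaplan and Sharir \cite{EHKS} obtain $O(n^3\log s)$ in general, and
$O(n^2\log^2(nW)\log s)$ for integer coefficients bounded by $W$.

We prove three main theorems.
The first (Theorem~\ref{th:exp}) shows that the topological bounds for decision trees can be exponentially far from the truth.
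The input consists of $d$ lists of $q$ matrices each, and the question is whether some product, with one factor from each list,
vanishes.
If the size of the matrices exceeds $2D$, then every decision tree of degree $D$ has height at least
$$(qd/D)^d.$$
For $D=d$ this means that exhaustive search is optimal.
With suitable parameters the bound is $2^{\Omega(n^{1/3})}$ for tests of degree $\Theta(n^{1/3})$.
The proof moves the input to infinity along an orbit of the symmetry group of the problem, where each test behaves
like a highest weight vector.

The second theorem (Theorem~\ref{th:real}) passes the ceiling for computation trees with no restrictions.
Some unions of $s$ hyperplanes require height
$$\frac{c_1n^2\log s}{\log n}-c_2n^2.$$
Thus, up to logarithms, one has to pay $n$ operations for each of the $n\log s$ tests.
The proof uses an adversary over a non-archimedean field.

The third theorem (Theorem~\ref{th:converse}) shows that this can happen only when the coefficients are large.
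For a union $\Sigma$ of hyperplanes with integer coefficients bounded by $W$ there is a computation tree of height
$$O\bigl(\log {\rm b}_0(\Real^n\setminus\Sigma)+n^2+n^{3/2}\sqrt{\log W}\bigr).$$
Hence Ben-Or's bound is tight whenever the first term dominates.
This includes Knapsack, the problem with which the method began.

The results have the following limits.
The exponential bound does not apply to computation trees of unrestricted degree.
For decision trees some restriction on degrees is necessary, since otherwise $O(n\log(sd))$ tests always suffice \cite{Gr}.
The second theorem proves the existence of hard arrangements without listing their coefficients.
The third is non-uniform, and says nothing about the time needed to construct the tree.

\section{Tools}

Here we state the known facts used below.
Logarithms are to base 2, and all unspecified constants are absolute.
We write ${\rm b}_0(S)$ for the number of connected components of $S$, and $|\cdot|$ for the Euclidean norm.

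\subsection{Counting cells}

\begin{proposition}[\cite{Ben-Or}]\label{pr:benor}
A computation tree testing membership in $S\subset\Real^n$, or in its complement, has height at least
$c_1\log{\rm b}_0(S)-c_2n$, where $c_1,c_2>0$.
\end{proposition}

\begin{proposition}[see \cite{BPR}, Chapter~7]\label{pr:signs}
Any $s\ge1$ polynomials of degree at most $d\ge1$ realize $O(sd)^n$ sign vectors on $\Real^n$.
The total Betti number of the union of their zero sets is also $O(sd)^n$.
\end{proposition}

Let $H$ be a finite ordered set of non-zero linear forms on $\Real^n$.
The {\em faces} of $H$ are the non-empty sets obtained by fixing the signs of all forms.
The open faces are {\em chambers}, and the intersections of kernels are {\em flats}.
A {\em broken circuit} is a minimal dependent subset of $H$ with its first element removed.

\begin{proposition}[Whitney, Zaslavsky; see \cite{St}]\label{pr:nbc}
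The number of chambers equals the number of subsets of $H$ containing no broken circuit.
\end{proposition}

\subsection{Weights}
In a finite-dimensional rational representation of ${\rm GL}_r(\Real)$, a vector has {\em weight}
$\lambda\in\Z^r$ if ${\rm diag}(t_1,\ldots,t_r)$ multiplies it by $\prod t_a^{\lambda_a}$.
The matrix unit $E_{ab}$ of the Lie algebra takes vectors of weight $\lambda$ to vectors of weight $\lambda+e_a-e_b$.

\begin{proposition}[see \cite{FH}, Lecture~11]\label{pr:sl2}
Let $v\neq0$ have weight $\lambda$, and let $E_{ab}v=0$ for some $a\neq b$.
Then $\lambda_a\ge\lambda_b$.
If $\lambda_a=\lambda_b$, then $v$ is fixed by the copy of ${\rm SL}_2(\Real)$ acting on the coordinates $a,b$.
\end{proposition}

\subsection{Hahn series}
Let $K$ be the field of formal series $\sum c_\gamma\zeta^\gamma$ with real coefficients, real exponents and
well-ordered support.
It is real closed, and $\zeta$ is a positive infinitesimal.
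The least exponent in a series $c$ is denoted by $\ord c$, with $\ord0=\infty$.
If $\ord c\ge0$, the {\em residue} of $c$ is its constant term.

\begin{proposition}[Abhyankar's inequality; see \cite{EP}, Section~3.4]\label{pr:abh}
Let $F\subset K$ be a finitely generated field.
Let $\Gamma\subset\Real$ be the $\Q$-linear span of $\ord(F\setminus\{0\})$, and let $\kappa\subset\Real$ be the field of
residues of elements of $F$.
Then
$$\dim_\Q\Gamma+\trdeg_\Q\kappa\le\trdeg_\Q F.$$
\end{proposition}

\section{An exponential lower bound}

Fix integers $d\ge2$ and $q,r\ge1$.
An input $M$ consists of matrices $M_{i,j}$, where $1\le i\le d$ and $1\le j\le q$.
They have size $1\times r$ for $i=1$, size $r\times1$ for $i=d$, and size $r\times r$ otherwise.
So there are $n=q((d-2)r^2+2r)$ variables.
For $\jj=(j_1,\ldots,j_d)\in\{1,\ldots,q\}^d$ let
$$P_\jj(M):=M_{1,j_1}M_{2,j_2}\cdots M_{d,j_d},$$
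and let $\Sigma_{d,q,r}\subset\Real^n$ be the union of the $q^d$ hypersurfaces $\{P_\jj=0\}$.

\begin{theorem}\label{th:exp}
Let $D\ge d$ and $r\ge2D+1$.
Every algebraic decision tree of degree $D$ testing membership in $\Sigma_{d,q,r}$ has height at least $(qd/D)^d$.
\end{theorem}

\begin{remark}
Take $D=d$, $q=2$, $r=2d+1$.
Then $n=\Theta(d^3)$, and the least possible height is exactly $2^d$.
By Proposition~\ref{pr:signs}, the logarithm of the total Betti number is only $O(n^{4/3})$.

The tests may also have much larger degree than the polynomials $P_\jj$.
For any $D\ge d$, the choice $q=\lceil2D/d\rceil$, $r=2D+1$ gives the lower bound $2^d$ with $n=O(D^3)$.
\end{remark}

The group $G:={\rm GL}_r(\Real)^{d-1}\times(\Real\setminus\{0\})^{dq}$ acts on inputs from the right.
For $g=(g_1,\ldots,g_{d-1},(t_{i,j}))$ we put
$$(Mg)_{i,j}:=t_{i,j}\,g_{i-1}^{-1}M_{i,j}\,g_i,\qquad g_0=g_d=1.$$
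This multiplies each $P_\jj$ by a non-zero number, and so preserves $\Sigma_{d,q,r}$.
The formula $(gf)(M):=f(Mg)$ makes the space $V$ of polynomials of degree at most $D$ a representation of $G$.
Monomials are weight vectors for the diagonal subgroup of $G$.

For $1\le i<d$, call the column indices of the matrices $M_{i,j}$ and the row indices of the matrices $M_{i+1,j}$
{\em indices at junction $i$}.
A variable has at most one index at each junction.
Hence a monomial in $V$ uses at most $D$ indices at junction $i$, and its weight for the $i$-th factor ${\rm GL}_r$
is zero at all unused indices.

Put $\nu:=D+1$.
Let $Z\subset\Real^n$ be the subspace on which all variables having the index $\nu$ at some junction vanish.
For $M\in Z$, a tuple $\jj$ and $\xi\in\Real^d$, let $M[\jj,\xi]$ be obtained from $M$ by writing $\xi_i$ in the
position $(\nu,\nu)$ of $M_{i,j_i}$ for each $i$ (in the position $\nu$ if $i=1$ or $i=d$).
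Then
\begin{equation}\label{eq:flip}
P_\jj(M[\jj,\xi])=P_\jj(M)+\xi_1\cdots\xi_d .
\end{equation}

A {\em highest weight vector} is a non-zero weight vector killed by all $E_{ab}$ with $a<b$, in every factor ${\rm GL}_r$.

\begin{lemma}\label{le:blind}
Let $\varphi\in V$ be a highest weight vector. Then
\begin{itemize}
\item[(i)] $\varphi$ does not vanish identically on $Z$;
\item[(ii)] for all but at most $(D/d)^d$ tuples $\jj$, we have $\varphi(M[\jj,\xi])=\varphi(M)$ for all $M\in Z$ and
$\xi\in\Real^d$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix a junction, and let $\lambda\in\Z^r$ be the corresponding weight of $\varphi$.
By Proposition~\ref{pr:sl2}, $\lambda_1\ge\cdots\ge\lambda_r$.
At most $D$ of these numbers are non-zero, and $r\ge2D+1$, so $\lambda_\nu=0$.

(i) Take a monomial occurring in $\varphi$, and suppose that it uses the index $\nu$ at this junction.
Choose an index $a$ that it does not use there.
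Then $\lambda_a=0=\lambda_\nu$.
By Proposition~\ref{pr:sl2}, $\varphi$ is fixed by the rotation that exchanges the coordinates $a$ and $\nu$ up to sign.
So $\varphi$ contains a monomial that avoids $\nu$ at this junction and uses the same indices as before at the others.
Treating the junctions in turn, we find a monomial of $\varphi$ that avoids $\nu$ everywhere.
Hence $\varphi|_Z\neq0$.

(ii) Consider the element of $G$ that scales the coordinate $\nu$ at junction $i$ by $t$.
It fixes $\varphi$, since $\lambda_\nu=0$, and it fixes all points of $Z$.
On $M[\jj,\xi]$ it acts by $(\xi_i,\xi_{i+1})\mapsto(t\xi_i,\xi_{i+1}/t)$.
Therefore, for fixed $M\in Z$, the value $\varphi(M[\jj,\xi])$ is a polynomial in the product $\xi_1\cdots\xi_d$.
It is constant, and equal to $\varphi(M)$, unless $\varphi$ depends on each of the matrices $M_{1,j_1},\ldots,M_{d,j_d}$.

Being a weight vector for the scalings $t_{i,j}$, the polynomial $\varphi$ is homogeneous in each matrix separately.
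So it depends on at most $D$ matrices.
If $D_i$ of them belong to the $i$-th list, the number of exceptional tuples is at most $D_1\cdots D_d\le(D/d)^d$.
\end{proof}

The next lemma turns all tests of a tree into highest weight vectors at once.
Replacing tests by their leading terms is a familiar step (see \cite{GKMS}).
Degeneration to a highest weight vector is classical, and is used for circuit lower bounds in \cite{AF}.

\begin{lemma}\label{le:limit}
Let ${\mathcal F}\subset V\setminus\{0\}$ be finite or countable.
There is a family $g_\tau\in G$, $\tau>0$, such that for each $f\in{\mathcal F}$ and a suitable integer $w$, the polynomials
$\tau^{-w}g_\tau f$ converge to a highest weight vector $f^*$ as $\tau\to\infty$.
\end{lemma}

\begin{proof}
Let $\theta(\tau)\in G$ be diagonal, with entries that are integer powers of $\tau$.
It multiplies a vector of weight $\lambda$ by $\tau^{\ip{\lambda}{\theta}}$.
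Choose the exponents strictly decreasing in each factor ${\rm GL}_r$, and such that $\ip{\lambda}{\theta}$ takes distinct
values on the finitely many weights of $V$.

For $f\in{\mathcal F}$ let $U$ be the linear span of the orbit $Gf$.
Let $\lambda$ be the weight of $U$ with the largest value $w$ of $\ip{\lambda}{\theta}$, and let $\pi$ be the projection of
$U$ onto the weight space $U_\lambda$.
An operator $E_{ab}$ with $a<b$ preserves $U$ and increases the pairing with $\theta$, so it kills $U_\lambda$.
The rational map $g\mapsto\pi(gf)$ is not identically zero, because $Gf$ spans $U$.
Its zero set in $G$ therefore has measure zero, and we can choose one $g$ such that $f^*:=\pi(gf)\neq0$ for all
$f\in{\mathcal F}$.
Put $g_\tau:=\theta(\tau)g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:exp}]
Suppose that a tree has height $k<(qd/D)^d$.
We may assume that it never tests the zero polynomial.
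Apply Lemma~\ref{le:limit} to the set of all its tests.
By Lemma~\ref{le:blind}(i), there is a point $M\in Z$ at which all $f^*$ and all $P_\jj$ are non-zero.

Consider the path that leaves each test $f$ along the edge given by the sign of $f^*(M)$.
It contains at most $k$ tests, and $k(D/d)^d<q^d$.
By Lemma~\ref{le:blind}(ii), there is a tuple $\jj$ such that $f^*(M[\jj,\xi])=f^*(M)$ for all $\xi$ and all tests
$f$ on the path.
Using (\ref{eq:flip}), choose $\xi$ so that $P_\jj$ vanishes at $M':=M[\jj,\xi]$.

For each test $f$ on the path, both $\tau^{-w}f(Mg_\tau)$ and $\tau^{-w}f(M'g_\tau)$ tend to $f^*(M)\neq0$.
So for large $\tau$ the inputs $Mg_\tau$ and $M'g_\tau$ both follow this path.
The second belongs to $\Sigma_{d,q,r}$ and the first does not, a contradiction.
\end{proof}

\begin{remark}
One third of the bound holds for randomized trees with two-sided error $1/3$, that is, for distributions on countably many trees
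of degree $D$ and height at most $k$.
Indeed, $g_\tau$ and $M$ can be chosen for all trees simultaneously.
By averaging, some $\jj$ is exceptional for a test on the path with probability at most $k(D/(qd))^d$.
Letting $\tau\to\infty$, we see that this probability must be at least $1/3$.
\end{remark}

\section{Arrangements with arbitrary coefficients}

\begin{theorem}\label{th:real}
For all $n\ge4$ and $s\ge2$ there is a union of at most $s$ hyperplanes in $\Real^n$, with integer coefficients, such that
every algebraic computation tree testing membership in it has height at least
$$\frac{c_1n^2\log s}{\log n}-c_2n^2,$$
where $c_1,c_2$ are positive constants.
\end{theorem}

Let $m\ge2$, $\ell\ge1$ and $L:=m\ell$.
Let $a=(a_{i,p})$, where $1\le i\le m$ and $1\le p\le L$, be a family of vectors with $m$ coordinates in a real closed field.
For $R\subset\{1,\ldots,L\}$ put $a_{i,R}:=\sum_{p\in R}a_{i,p}$.
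In the space with coordinates $z_1,\ldots,z_m,y_1,\ldots,y_m$ define
$$\Sigma(a):=\bigcup_{i=1}^m\ \bigcup_{|R|\le\ell}\{y_i=\ip{a_{i,R}}{z}\}.$$
This is a union of at most $m(em)^\ell$ hyperplanes.

We first work over the field $K$.
Choose real numbers $\gamma_{i,p}$, linearly independent over $\Q$, with $\gamma_{i,1}<\cdots<\gamma_{i,L}$ for each $i$, and
a number $\gamma_\infty$ exceeding all of them.
Choose vectors $b_{i,p}\in\Real^m$ whose first coordinates equal 1 and whose other coordinates, taken together, are algebraically
independent over $\Q$.
Put
\begin{equation}\label{eq:a}
a_{i,p}:=\zeta^{\gamma_{i,p}}b_{i,p}.
\end{equation}

\begin{lemma}\label{le:adv}
If a computation tree of height $k$ with constants in $K$ tests membership in $\Sigma(a)\subset K^{2m}$, then
$2k+m^2+1\ge m^2\ell$.
\end{lemma}

Bounding complexity by the transcendence degree of the constants goes back to Motzkin and Belaga (see \cite{BCS}, Chapter~5),
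and adversaries with infinitesimals appear in \cite{Er}.
In our situation the hyperplanes closest to an input involve only $m^2$ parameters.
We show that the tree must also pay for the hyperplanes that it passes while searching for them.

\begin{proof}
We first construct a path in the tree, and then count the constants on it.
Keeping track of numerators and denominators, we regard each branch vertex as testing the sign of a polynomial $f(z,y)$
with coefficients in the ring generated by the constants on the path to that vertex.

{\em States.}
A {\em state} assigns to each $i$ a pointer $p_i\in\{1,\ldots,L+1\}$ and a set $R_i\subset\{1,\ldots,p_i-1\}$ with
$|R_i|\le\ell$.
The index $i$ is {\em frozen} if $p_i=L+1$ or $|R_i|=\ell$, and {\em active} otherwise.
There are two moves for an active index.
To {\em skip} $(i,p_i)$ is to increase $p_i$ by 1.
To {\em take} $(i,p_i)$ is to add $p_i$ to $R_i$ and then increase $p_i$ by 1.
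In a given state we abbreviate $\gamma_i:=\gamma_{i,p_i}$ and $b_i:=b_{i,p_i}$, and substitute
\begin{equation}\label{eq:subst}
y_i=\ip{a_{i,R_i}}{z}+t_i\quad(i\text{ active}),\qquad
y_i=\ip{a_{i,R_i}}{z}+\zeta^{\gamma_\infty}\quad(i\text{ frozen}).
\end{equation}
A test $f$ becomes a polynomial $\tilde f(z,t)$.
Give a term $cz^\beta t^\alpha$ the {\em level} $\ord c+\sum\alpha_i\gamma_i$.
If $\tilde f\neq0$, let $w$ be the least level of its terms.
Then the polynomial $\zeta^{-w}\tilde f(z,(\zeta^{\gamma_i}t_i)_i)$ has coefficients of non-negative order.
Taking their residues, we get a non-zero polynomial $\init\tilde f\in\Real[z,t]$, whose monomials are those of level $w$.

There are finitely many tests and states.
Fix $z^0\in\Real^m$ at which no form $\ip{b_{i,p}}{z}$ vanishes, and no non-zero coefficient of any $\init\tilde f$, viewed as a
polynomial in $t$, vanishes.
The {\em inputs of a state} are the points given by (\ref{eq:subst}) with $z=z^0$ and $\ord t_i\ge\gamma_i$.
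Each move replaces this set by a non-empty subset.

{\em The path.}
Start at the root with all $p_i=1$ and $R_i=\emptyset$.
We maintain the property that all inputs of the current state reach the current vertex.
Suppose that this vertex tests $f$.
If $\tilde f=0$, follow the edge $f=0$.
Otherwise there are two cases.
\begin{itemize}
\item[(a)] Some $t_i$ occurs with two different exponents (possibly including 0) in the monomials of $\init\tilde f$.
Skip $(i,p_i)$ for one such $i$, and examine the same test again.
\item[(b)] We have $\init\tilde f=\varphi(z)t^\alpha$.
Take $(i,p_i)$ for every $i$ with $\alpha_i>0$.
On inputs of the new state, the old value $\zeta^{-\gamma_i}t_i$ has residue $\ip{b_i}{z^0}$ for each such $i$.
So $\zeta^{-w}f$ has residue $\varphi(z^0)\prod\ip{b_i}{z^0}^{\alpha_i}\neq0$ on all these inputs.
Follow the edge given by its sign.
\end{itemize}
Case (a) increases a pointer, so we eventually reach a leaf.
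In the final state, the input with all $t_i=\zeta^{\gamma_\infty}$ lies outside $\Sigma(a)$, because the exponent $\gamma_\infty$
occurs in no series $\ip{a_{i,R}}{z^0}$.
If some index $i$ were active, an input with $t_i=0$ would reach the same leaf and lie in $\Sigma(a)$.
Hence all indices end up frozen.

{\em The constants.}
Let $R_i^*$ be the final sets, and put $a_i^*:=a_{i,R_i^*}$.
Let $F$ be the field generated by the constants on the path, the coordinates of $a_1^*,\ldots,a_m^*$, and $\zeta^{\gamma_\infty}$.
Then $\trdeg_\Q F\le2k+m^2+1$.
Let $\Gamma$ and $\kappa$ be as in Proposition~\ref{pr:abh}.
We claim that $\gamma_{i,p}\in\Gamma$ whenever $(i,p)$ was skipped or taken, and that $b_{i,p}\in\kappa^m$ whenever it was taken.

We argue by backward induction along the sequence of moves.
Consider the state just before a move, and the test $f$ that caused it.
Let $\hat f(z,t)$ be obtained from $f$ by the substitution (\ref{eq:subst}) with $a_i^*$ in place of $a_{i,R_i}$.
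Then $\hat f\in F[z,t]$.
For frozen $i$ we have $a_i^*=a_{i,R_i}$, so $\hat f$ is obtained from $\tilde f$ by the shifts
$t_i\mapsto t_i+\ip{a_i^*-a_{i,R_i}}{z}$.
The vector $\zeta^{-\gamma_i}(a_i^*-a_{i,R_i})$ has residue $\delta_ib_i$, where $\delta_i=1$ if $p_i\in R_i^*$ and $\delta_i=0$
otherwise.
It follows that $\hat f$ has the same least level $w$ as $\tilde f$, and
\begin{equation}\label{eq:shift}
(\init\hat f)(z,t)=(\init\tilde f)\bigl(z,(t_i+\delta_i\ip{b_i}{z})_i\bigr).
\end{equation}

In case (b), this gives $\init\hat f=\varphi(z)\prod_j(t_j+\ip{b_j}{z})^{\alpha_j}$.
Let $\alpha_i>0$, and let $u,u'\in F[z]$ be the coefficients of $t^\alpha$ and $t^\alpha/t_i$ in $\hat f$.
The corresponding coefficients in $\init\hat f$ are $\varphi(z)$ and $\alpha_i\varphi(z)\ip{b_i}{z}$, both non-zero.
So the least orders of the coefficients of $u$ and of $u'$ differ by $\gamma_i$, and $\gamma_i\in\Gamma$.
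Divide each of $u,u'$ by one of its coefficients of least order, and take residues.
We see that $\varphi(z)$ and $\varphi(z)\ip{b_i}{z}$ are real multiples of polynomials over $\kappa$.
Then so is their quotient $\ip{b_i}{z}$.
The first coordinate of $b_i$ is 1, hence $b_i\in\kappa^m$.

In case (a), let $(i,p_i)$ be the skipped pair.
Then $\delta_i=0$, and shifts of the other variables do not change the set of exponents of $t_i$.
By (\ref{eq:shift}), $\hat f$ has two terms of equal level with different exponents of $t_i$.
Hence $\gamma_i$ lies in the $\Q$-linear span of $\Gamma$ and the numbers $\gamma_j$, for active $j\neq i$.
Each of these pairs $(j,p_j)$ is skipped or taken later, since $j$ ends up frozen.
By induction $\gamma_j\in\Gamma$, and so $\gamma_i\in\Gamma$.
This proves the claim.

An index frozen with $p_i=L+1$ contributes $m\ell$ of the numbers $\gamma_{i,p}$ to $\Gamma$.
An index frozen with $|R_i|=\ell$ contributes at least $\ell$ of them to $\Gamma$, and $(m-1)\ell$ of our algebraically independent
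numbers to $\kappa$.
Thus $\dim_\Q\Gamma+\trdeg_\Q\kappa\ge m^2\ell$, and the lemma follows from Proposition~\ref{pr:abh}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:real}]
Let $m:=\lfloor n/2\rfloor$ and $\ell:=\lfloor\log(s/m)/\log(em)\rfloor$, so that $m(em)^\ell\le s$.
For odd $n$ one variable is left unused.
We may assume that $\ell\ge2$, as otherwise the bound is trivial for a suitable $c_2$.
Let $k$ be the largest integer with $2k+m^2+1<m^2\ell$.

Up to the values of their constants, there are finitely many trees of height at most $k$.
So the statement that none of them tests membership in $\Sigma(a)$ is a first-order formula in the coordinates of $a$.
By Tarski's theorem it is equivalent, over all real closed fields, to a Boolean combination of sign conditions on non-zero
integer polynomials.
By Lemma~\ref{le:adv}, it holds at the point (\ref{eq:a}).
The coordinates of this point are algebraically independent over $\Q$, so none of these polynomials vanishes there.
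The same strict sign conditions are then satisfied at a real point, and hence at a rational point $a$.
For this $a$, every tree has height at least $k+1\ge(m^2(\ell-1)-1)/2$, which gives the theorem.
\end{proof}

The theorem is nearly optimal.
The construction below is the vertical decomposition of Ezra and Sharir \cite{ES} (see also \cite{EHKS}).
We only observe that a tree can update the value of each constraint in constant time.

\begin{proposition}\label{pr:upper}
For any $s\ge2$ affine functions on $\Real^n$, $n\ge2$, there is a computation tree of height $O(n^2\log n\log s)$ locating the input.
\end{proposition}

\begin{proof}
It suffices to find the signs of half of the functions in $O(n^2\log n)$ steps.
Evaluate a sample of $\rho$ functions at the input $x$.
Record their signs as constraints $g>0$ or $g\ge0$, an equation being a pair of weak constraints.

For $j=n,\ldots,1$ do the following.
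Scale the current constraints by positive constants, so that the coefficient of $x_j$ is $0$ or $\pm1$.
Among those with coefficient $+1$, if any, select a constraint $g_0$ with the least value at $x$, preferring a strict one
in case of a tie, and set it aside.
Replace each other $g$ in this group by $g-g_0\ge0$, or by $g-g_0>0$ if $g$ is strict and $g_0$ is weak.
The new constraint holds at $x$, and together with $g_0$ it implies the old one.
Treat the coefficient $-1$ in the same way.

The total cost is $O(n\rho)$.
The constraints left at the end are constant and true.
So the selected constraints define a set $\Pi\ni x$ on which all sampled functions have constant signs.
This set is determined by the original constraints from which the selected ones descend, listed in $2n$ slots, some possibly empty.
In terms of positions in the sample there are at most $(4\rho+1)^{2n}$ such lists.

Now draw the sample uniformly and independently.
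Fix a list and the functions in it, and suppose that more than half of all $s$ functions have non-constant sign on the resulting set $\Pi$.
The other draws avoid these functions with probability at most $2^{2n-\rho}$.
For a suitable $\rho=O(n\log n)$ we have $(4\rho+1)^{2n}2^{2n-\rho}<1$, so some sample works for all $x$.
\end{proof}

\section{Arrangements with small coefficients}

\begin{theorem}\label{th:converse}
Let $\Sigma\subset\Real^n$ be a union of affine hyperplanes whose equations have integer coefficients of absolute value at most $W$.
There is an algebraic computation tree of height
$$O\bigl(\log {\rm b}_0(\Real^n\setminus\Sigma)+n^2+n^{3/2}\sqrt{\log W}\bigr)$$
that locates the input with respect to these equations, and in particular tests membership in $\Sigma$.
Its only arithmetic operations are additions, subtractions and multiplications by constants.
\end{theorem}

In the two lemmas below, $n\ge2$ and $H\subset\Z^n\setminus\{0\}$ is a set of vectors spanning $\Real^n$, with entries of
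absolute value at most $W$.
We view them as linear forms.

\begin{definition}
Let $0<\eta<1$.
A set $Q\subset\Real^n$ with a marked point $x_Q$ is an {\em $\eta$-type} if for every $x\in Q$ and every non-empty $E\subset H$
there is $\lambda>0$ such that
$$\max_{h\in E}|h(\lambda x-x_Q)|\le\eta\max_{h\in E}|h(x_Q)|.$$
\end{definition}

Thus one point approximates all of $Q$ at every scale.
The first lemma says that there are not many more types than chambers.

\begin{lemma}\label{le:types}
If $H$ has $B$ chambers, then $\Real^n$ can be covered by $\eta$-types whose number is at most $B\,(n\log(2W)/\eta)^{O(n)}$.
\end{lemma}

\begin{proof}
We first count chains of faces.
Order $H$.
For a complete flag of flats $\Real^n=L_0\supset\cdots\supset L_n=0$, let $h_i$ be the first form that vanishes on $L_i$ but not on
$L_{i-1}$.
The ordered basis $h_1,\ldots,h_n$ determines the flag.
Let $h$ be any other form, and let $i$ be the least index such that $h$ vanishes on $L_i$.
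Then $h_i$ precedes $h$, and occurs in the expansion of $h$ in this basis.
So the basis contains no broken circuit, and by Proposition~\ref{pr:nbc} there are at most $n!\,B$ flags.
A maximal chain of non-zero faces is determined by their linear spans and $n$ choices of a side.
Hence there are at most $4^nn!\,B$ chains of non-zero faces in all.

The closure of a non-zero face $F$ is a pointed cone.
Choose a primitive integer vector $v(F)$ on one of its extreme rays.
By Cramer's rule, $|h(v(F))|\le\Delta:=n!\,W^n$ for all $h\in H$.
Given $x\in F$, subtract the largest multiple of $v(F)$ that leaves the point in the closure of $F$.
The result lies in a face of smaller dimension.
Repeating, we get
$$x=t_1v_1+\cdots+t_kv_k,\qquad t_i>0,$$
where $v_i=v(F_i)$ for a chain $F=F_1,\ldots,F_k$.
(The origin corresponds to the empty chain.)
All $v_i$ lie in the closure of $F_1$, so
\begin{equation}\label{eq:nocancel}
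|h(x)|=\sum_it_i|h(v_i)|\qquad\text{for all }h\in H.
\end{equation}

Fix a chain.
Put $\delta:=\eta/2$, and let $P$ be the least integer with $(1+\delta)^P\ge n\Delta/\delta$.
Divide the positive vectors $t$ into classes according to the signs of all $t_i-(1+\delta)^pt_j$, for integers $|p|\le P$.
By Proposition~\ref{pr:signs}, there are $(n\log(2W)/\eta)^{O(n)}$ classes.
We check that the points $x$ coming from one class, with any one of them marked, form an $\eta$-type.

Let $x,x'$ come from $t,t'$ in the same class, and let $E\subset H$.
Let $J$ be the set of $i$ such that $h(v_i)\neq0$ for some $h\in E$.
If $J$ is empty, there is nothing to prove.
Otherwise choose $j\in J$ with the largest $t'_j$, and rescale $x$ and $x'$ so that $t_j=t'_j=1$.
For $i\in J$, either both $t_i$ and $t'_i$ are less than $\delta/(n\Delta)$, or both lie in one interval
$[(1+\delta)^{p-1},(1+\delta)^p]$.
In either case $|t_i-t'_i|\le\delta t'_i+\delta/(n\Delta)$.
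By (\ref{eq:nocancel}),
$$|h(x-x')|\le\delta|h(x')|+\delta\qquad\text{for all }h\in E.$$
Also $\max_{h\in E}|h(x')|\ge\max_{h\in E}|h(v_j)|\ge1$, which gives the required inequality.
\end{proof}

The tree in the next lemma repeatedly approximates the input and discards the forms whose signs have become clear, as in
\cite{MadH, FT}.
It rescales the remaining forms, as in \cite{KLM2, HKLM}, but only by maps that cost $O(n)$ operations.
Progress is measured by the covolume of a lattice, as in \cite{Ji}.
Reading all the digits of each approximation would cost about $n^3$ steps in total.
To avoid this we apply Fredman's halving principle \cite{Fr} to the list of types.

\begin{lemma}\label{le:locate}
Let $0<\eps\le2^{-n}$ and $\eta:=\eps^2/(16n^{3/2})$.
If $\Real^n$ is covered by $N$ $\eta$-types, then there is a computation tree of height
$$O\left(\log N+n^2+\frac{n^2\log(nW)}{\log(1/\eps)}\right)$$
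that locates the input with respect to $H$ and uses only linear operations.
\end{lemma}

\begin{proof}
We describe the tree as a procedure that maintains the following data:
\begin{itemize}
\item the set $E\subset H$ of forms whose signs are still to be found;
\item a subspace $S\supset E$ spanned by integer vectors, and an injective linear map $A:S\to\Real^n$ with $|Ah|\le1$ for all $h\in E$;
\item a list of types, which includes every type of the cover that contains the input $x$.
\end{itemize}
These data depend only on the current vertex, so they cost nothing.
For $x'\in\Real^n$ let $y(x')$ be the unique vector in $A(S)$ such that
$$h(x')=\ip{Ah}{y(x')}\qquad\text{for all }h\in S.$$
The tree keeps the $n$ coordinates of $y=y(x)$ as computed values.
Initially $E=H$, $S=\Real^n$, $A=I/(\sqrt nW)$, and the list contains all $N$ types.
While $E\neq\emptyset$, perform the first applicable step among the following three.
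\medskip

\noindent{\bf Projection.}\quad
If $E$ does not span $S$, replace $S$ by the span of $E$ and restrict $A$ to it.
The new $y$ is the orthogonal projection of the old one onto the new $A(S)$.
This costs $O(n)$ operations for each dimension lost.
\medskip

\noindent{\bf Stretching.}\quad
Suppose that there is a unit vector $u\in A(S)$ with $|\ip{Ah}{u}|\le\eps$ for all $h\in E$.
Put $T:=2^{-1/2}(I+(\eps^{-1}-1)uu^\top)$, and replace $A$ by $TA$ and $y$ by $T^{-1}y$.
This costs $O(n)$ operations.
The map $T$ is symmetric and preserves $A(S)$, and $|TAh|^2\le(1+1)/2=1$ for $h\in E$.
So all requirements still hold.
\medskip

\noindent{\bf Measurement.}\quad
If neither of these steps applies, then
\begin{equation}\label{eq:norms}
\eps|y(x')|\le\max_{h\in E}|h(x')|\le|y(x')|\qquad\text{for all }x'\in\Real^n.
\end{equation}
Compute $\|y\|_1=\sum|y_i|$ in $O(n)$ steps.
If it is zero, then all forms in $E$ vanish at $x$, and we stop.
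Otherwise, for any type $Q\ni x$, (\ref{eq:norms}) gives $\lambda>0$ with
$$|\lambda y(x)-y(x_Q)|\le(\eta/\eps)|y(x_Q)|.$$
In particular $y(x_Q)\neq0$, so we delete from the list all types with $y(x_Q)=0$.
Write $w(x'):=y(x')/\|y(x')\|_1$.
In any norm, the normalizations of non-zero vectors $v,v'$ are at distance at most $2\|v-v'\|/\|v'\|$.
Therefore
\begin{equation}\label{eq:close}
\|w(x)-w(x_Q)\|_1\le2\sqrt n\,\eta/\eps=\eps/(8n)=:\sigma\qquad\text{whenever }x\in Q.
\end{equation}

For each $i=1,\ldots,n$ do the following.
Let $c$ be a median of the numbers $w_i(x_Q)$ over the current list.
Test whether $|w_i(x)-c|\le\sigma$, by comparing $y_i$ with $(c\pm\sigma)\|y\|_1$.
If so, pass to the next $i$.
Otherwise call the test {\em failed}.
If $w_i(x)>c+\sigma$, delete all types with $w_i(x_Q)\le c$, and if $w_i(x)<c-\sigma$, delete all types with $w_i(x_Q)\ge c$.
By (\ref{eq:close}), no deleted type contains $x$.
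Then repeat with the same $i$.

At the end each $w_i(x)$ is confined to a known interval of length $2\sigma$.
Fix any input $x^0$ reaching the current vertex (if there is none, make the vertex a leaf), and put $u:=y(x^0)/|y(x^0)|$.
We have $|w(x)-w(x^0)|\le2\sigma\sqrt n$ and $|w(x^0)|\ge1/\sqrt n$, so
$$\bigl|\,y/|y|-u\,\bigr|\le4n\sigma=\eps/2.$$
Hence, for each $h\in E$ with $|\ip{Ah}{u}|>\eps$, the sign of $h(x)$ is that of $\ip{Ah}{u}$.
Remove these forms from $E$.
\medskip

After a measurement the procedure stops, projects, or stretches, since the vector $u$ now satisfies the condition for stretching.
A failed test removes at least half of the list, which never becomes empty.
So there are at most $\log N$ failed tests on any path, each costing $O(1)$ steps.
Apart from these, a measurement costs $O(n)$ steps.
There are at most $n$ projections, with total cost $O(n^2)$.
It remains to count the stretchings.

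Let $\Phi$ be the covolume of the lattice $A(\Z^n\cap S)$ in $A(S)$.
Initially $\Phi=(\sqrt nW)^{-n}$.
A stretching multiplies $\Phi$ by $\eps^{-1}2^{-(\dim S)/2}\ge\eps^{-1/2}$.
After a stretching, $S$ is spanned by integer vectors $h$ with $|Ah|\le1$, so $\Phi\le1$ by Hadamard's inequality.

A projection does not decrease $\Phi$.
Indeed, it can occur only directly after a measurement, and before that measurement the old space $S$ was spanned by forms with $|Ah|\le1$.
A basis of the new lattice can be completed by such vectors $Ah$ to a basis of a sublattice of finite index in the old lattice.
The covolume of this sublattice is at least the old $\Phi$ and at most the new $\Phi$.

It follows that there are at most $2n\log(\sqrt nW)/\log(1/\eps)$ stretchings, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:converse}]
Homogenize the equations with a new variable, whose value will be 1, and add the $n+1$ coordinate forms.
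The resulting set $H$ spans $\Real^{n+1}$ and has at most $2^{n+1}{\rm b}_0(\Real^n\setminus\Sigma)$ chambers.
Apply Lemmas~\ref{le:types} and~\ref{le:locate} in dimension $n+1$, with
$$\log(1/\eps)=n+1+\sqrt{n\log W}.$$
Then
$$\log N\le\log{\rm b}_0(\Real^n\setminus\Sigma)+O(n\log(1/\eps)).$$
Both $n\log(1/\eps)$ and the last term in Lemma~\ref{le:locate} are $O(n^2+n^{3/2}\sqrt{\log W})$.
\end{proof}

\section{Applications}

We conclude with some specific problems whose complexity is determined by Theorems~\ref{th:converse} and~\ref{th:exp}.

\subsection*{``Knapsack''}
Fix a positive integer $W$.
\medskip

{\em Given real numbers $x_1,\ldots,x_n$, decide whether $a_1x_1+\cdots+a_nx_n=1$ for some $a_1,\ldots,a_n\in\{0,\ldots,W\}$.}
\medskip

The classical problem is the case $W=1$.

\begin{theorem}
For all sufficiently large $n$ and all $W$, the least height of an algebraic computation tree solving this problem is
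$\Theta(n^2\log(W+1))$.
\end{theorem}

\begin{proof}
There are fewer than $(W+1)^n$ hyperplanes, so the upper bound follows from Proposition~\ref{pr:signs} and Theorem~\ref{th:converse}.
The lower bound is well known, and we recall the argument.
Let $m:=\lfloor n/2\rfloor$, and fix $x_1,\ldots,x_m$ so that $1,x_1,\ldots,x_m$ are linearly independent over $\Q$.
Each of the other variables must avoid the $(W+1)^m$ distinct values $1-\sum_{i\le m}a_ix_i$.
Points that differ in the position of some variable among these values lie in different chambers.
So there are at least $(W+1)^{m(n-m)}$ chambers, and Proposition~\ref{pr:benor} applies.
\end{proof}

\subsection*{``Sorting subset sums''}
Apply Theorem~\ref{th:converse} to all non-zero forms with coefficients in $\{-1,0,1\}$.
We get a computation tree of height $O(n^2)$ whose leaves determine the order of all $2^n$ subset sums of $n$ real numbers.
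This is optimal, since such a tree for $x_1,\ldots,x_n,1$ solves Knapsack.
The same tree minimizes a linear function over any fixed subset of $\{0,1\}^n$.
For example, it finds a shortest travelling salesman tour in a fixed graph with $n$ weighted edges.

\subsection*{``Orthogonal vectors''}
\mbox{}\medskip

{\em Given two lists of $q$ vectors in $\Real^r$, decide whether a vector from the first list is orthogonal to a vector from the second.}
\medskip

This is Hopcroft's incidence problem in homogeneous coordinates, and it is the case $d=2$ of Theorem~\ref{th:exp}.
For any fixed $D\ge2$ and $r\ge2D+1$, its complexity for decision trees of degree $D$ is therefore $\Theta(q^2)$, whereas
Betti numbers give at most $O(q\log q)$.
With $D$ lists in place of two, the same theorem gives a problem in $n$ variables of complexity $\Theta(n^D)$ for trees of degree $D$,
for which Betti numbers give at most $O(n\log n)$.

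\end{document}
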